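\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
 \newtheorem{theorem}{Theorem}[section]
 \newtheorem{proposition}[theorem]{Proposition}
 \newtheorem{lemma}[theorem]{Lemma}
 \newtheorem{corollary}[theorem]{Corollary}
 \newtheorem{fact}[theorem]{Fact}
 \newtheorem{introtheorem}{Theorem}
 \renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{remark}
 \newtheorem{definition}[theorem]{Definition}
 \newtheorem*{remark*}{Remark}
 \newtheorem{example}[theorem]{Example}
 \newtheorem*{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\boldsymbol{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inner}[2]{\left\langle{#1},{#2}\right\rangle}

\title[Fronts of negative curvature]{
  Fronts of negative curvature\\
  and the sharp Efimov theorem in Riemannian 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

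\begin{document}
\begin{abstract}
Efimov proved that a complete surface in $\R^3$ cannot have Gaussian
curvature bounded above by a negative constant. Schlenker extended this to
complete $3$-manifolds of pinched curvature, assuming bounds on the
derivatives of both curvatures, and left open whether those bounds are needed.
We remove them, together with the completeness of the ambient space, and we
find the exact constant: if the sectional curvature lies in $[a,b]$, then
every complete surface has $\sup K\ge a$ when $3a+b\le0$, and
$\sup K\ge-(b-a)^2/(8(a+b))$ when $3a+b>0$. A complete front whose curvature
stays uniformly below this constant near infinity has finitely many ends, each
of finite area. These results follow from an intrinsic theorem on tensors that
satisfy the Codazzi equation only approximately.
\end{abstract}
\maketitle

\section{Introduction}
Let $M^2$ be a connected $2$-manifold and $N^3$ a Riemannian $3$-manifold.
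A smooth map
\[
   f\colon M^2\longrightarrow N^3
\]
is a \emph{front} if it has a unit normal field $\nu$ such that $(f,\nu)$
immerses $M^2$ in the unit tangent bundle. Following \cite{KUY,KRUY}, we call
$f$ \emph{complete} if its first fundamental form agrees with a complete
Riemannian metric outside a compact set, and \emph{weakly complete} if the sum
of its first and third fundamental forms is complete.

Singular points are admitted because a curvature condition often leaves few
complete immersions, or none. Two questions then arise: when are singular
points unavoidable, and what does completeness force on the ends? For flat
fronts in hyperbolic space $H^3$ both have been answered. The only complete
flat surfaces are horospheres and cylinders, and Kokubu, Rossman, Umehara and
Yamada \cite[Theorem~A]{KRUY} showed that complete flat fronts are of finite
type. For negative Gaussian curvature $K$ in $\R^3$, Efimov \cite{E} (see also
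\cite{KM}) proved that no complete surface has $\sup K<0$. G\'alvez,
Mart\'\i nez and Teruel \cite{GMT} showed that complete ends with $\sup K<0$
have finite area; see also Mendon\c{c}a \cite{M}.

Efimov's proof relies on the linear structure of $\R^3$. By another method,
Schlenker treated the other space forms \cite{S1}, and then complete manifolds
$N^3$ with sectional curvature in an interval $[a,b]$ \cite{S2}. He showed that
there is no complete surface in $N^3$ with $K\le k<\min\{a,0\}$, provided that
\begin{equation}\label{eq:schlenker}
   (b-a)^2<16\,(\min\{b,0\}-k)(a-k)
\end{equation}
and that the derivatives of $|K|^{-1/2}$ and of the curvature of $N^3$ are
bounded. He left open whether the derivative bounds are necessary.

The purpose of this paper is to answer both questions for negative curvature,
with no hypothesis on $N^3$ except the bounds $a$ and $b$. We set
\[
   \kappa(a,b)=
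   \begin{cases}
      a & \text{if $3a+b\le0$},\\[4pt]
      -\dfrac{(b-a)^2}{8(a+b)} & \text{if $3a+b>0$},
   \end{cases}
\]
and prove:

\begin{introtheorem}\label{thm:A}
 Let $N^3$ be a Riemannian $3$-manifold, not necessarily complete, whose
 sectional curvature lies in $[a,b]$.
 \begin{enumerate}
  \item Every complete immersed surface in $N^3$ satisfies
        $\sup K\ge\kappa(a,b)$.
  \item If a complete front $f\colon M^2\to N^3$ satisfies
        $K\le\kappa(a,b)-\eps$ outside a compact set for some $\eps>0$, then
        $M^2$ has finite topology, and each end has finite area and finite
        total curvature.
 \end{enumerate}
\end{introtheorem}

For instance, \emph{a $3$-manifold with sectional curvature in $[-1,3]$
contains no complete surface with $\sup K<-1$}. For comparison,
\eqref{eq:schlenker} requires $k<-(1+\sqrt2)/2$ already when $[a,b]=[-1,1]$.
In Section~\ref{sec:example} we show that the constant is optimal for all
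$a\le b$:

\begin{introtheorem}\label{thm:B}
 For any $a\le b$ and $\eps>0$, there is a Riemannian $3$-manifold with
 sectional curvature in $[a,b]$ that contains a complete embedded surface of
 constant curvature less than $\kappa(a,b)+\eps$.
\end{introtheorem}

The ambient space enters Theorem~\ref{thm:A} only through the Gauss and Codazzi
equations. For a field $B$ of self-adjoint endomorphisms on a Riemannian
$2$-manifold, let $|d^\nabla B|$ be the length of
$(\nabla_{X}B)Y-(\nabla_{Y}B)X$, where $X,Y$ are orthonormal. Our main result
is the following intrinsic statement.

\begin{introtheorem}\label{thm:C}
 Let $(M^2,g)$ be a complete Riemannian $2$-manifold with Gaussian curvature
 $K$. Suppose that outside a compact set there is a smooth field $B$ of
 self-adjoint endomorphisms of $TM^2$ such that
 \begin{equation}\label{eq:hyp}
    \det B\le-\eps\,(1+|K|),\qquad
    |d^\nabla B|^2\le(4-\eps)\,K\det B
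 \end{equation}
 for some $\eps\in(0,1)$. Then $\int_{M^2}|K|\,dA<\infty$, and $M^2$ has finite
 topology.
\end{introtheorem}

Here $4-\eps$ cannot be replaced by $4$ (Example~\ref{ex:four}).
Theorem~\ref{thm:C} also applies to fronts with $K\le0$ in the sphere $S^3$, and
to spacelike surfaces in anti-de Sitter space (Corollary~\ref{cor:other}).

Section~\ref{sec:prelim} introduces the dual metric $g^*=g(B\,\cdot,B\,\cdot)$,
which may be incomplete, and a connection for it. In Section~\ref{sec:bigon} we
estimate the distance between the vertices of a bigon. In
Section~\ref{sec:rail}, the main step, we use this estimate to show that $g^*$
has no concave boundary. Section~\ref{sec:convex} turns this into a convexity
property, and in Section~\ref{sec:total} we prove Theorems~\ref{thm:C} and
\ref{thm:A} by an isoperimetric argument. Section~\ref{sec:example} also shows
that completeness cannot be replaced by weak completeness.

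\begin{remark*}
1) The general plan, from the absence of concave boundary to convexity and then
   to an area bound, is Efimov's. The rails of Section~\ref{sec:rail} are
   relatives of his chains of asymptotic arcs.
2) The dual connection, and the role of the number $4$ in comparing its
   curvature with its torsion, are due to Schlenker \cite{S2}, who also gave
   examples showing that \eqref{eq:schlenker} is nearly optimal. His derivative
   bounds serve to control asymptotic curves. The arguments of
   Sections~\ref{sec:bigon} and \ref{sec:rail} replace both that analysis and
   Efimov's main lemma on planar gradient maps.
3) Space forms, discussed in \cite{S1,GMT}, are the special case $a=b$, in which
   the torsion vanishes. In $H^2\times\R$ and $S^2\times\R$,
   Theorem~\ref{thm:A} gives $\sup K\ge-1$ and $\sup K\ge-1/8$, respectively.
   In these two spaces, constant curvature $K<-1$ was excluded in \cite{AEG}.
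\end{remark*}

\section{Preliminaries}\label{sec:prelim}
Let $(M^2,g)$ and $B$ be as in Theorem~\ref{thm:C}. We may assume that $M^2$ is
non-compact and, passing to a double cover, oriented. We write
$g=\inner{~}{~}$, and $J$ for the rotation by $\pi/2$ with respect to $g$.
Outside a compact set $Z$, we define
\[
   g^*(X,Y)=\inner{BX}{BY},\qquad \nabla^*_XY=B^{-1}\nabla_X(BY).
\]
Then $\nabla^*$ is compatible with $g^*$. After enlarging $Z$, we extend the
pair $(g^*,\nabla^*)$ to a Riemannian metric and a compatible connection on all
of $M^2$. Let $dA^*$ be the area element, $K^*$ the curvature and $T$ the
torsion, and let $\tau$ be the $g^*$-length of $T(e_1,e_2)$ for a
$g^*$-orthonormal basis $e_1,e_2$.

Outside $Z$, the map $B$ identifies $\nabla^*$ with $\nabla$, and
$T=B^{-1}d^\nabla B$. Hence (cf.\ \cite[Section~2]{S2})
\[
   dA^*=|\det B|\,dA,\qquad K^*=\frac{K}{\det B},\qquad
   \tau=\frac{|d^\nabla B|}{|\det B|}.
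\]
By \eqref{eq:hyp}, on $M^2\setminus Z$ we have $K\le0$ and
\begin{equation}\label{eq:dual}
   dA\le\frac{dA^*}{\eps},\qquad |K|\,dA=K^*dA^*,\qquad
   0\le K^*\le\frac1\eps,\qquad \tau^2\le(4-\eps)K^*.
\end{equation}
In particular, $K^*$ and $\tau$ are bounded on $M^2$.

From now on, a \emph{geodesic} means a geodesic of $\nabla^*$, and its length
is measured by $g^*$. The exponential map is denoted by $\exp^*$. We write
$\iota(p)\in(0,\infty]$ for the infimum of the $g^*$-lengths of divergent paths
starting at $p$. The function $\iota$ is either $1$-Lipschitz for $g^*$ or
identically infinite.

Consider a smooth family of curves $u\mapsto\Phi(u,v)$, with $g^*$-orthonormal
frames $e_1=\Phi_u$ and $e_2$ such that
\begin{equation}\label{eq:arc}
   \nabla^*_ue_1=-c\,e_2
\end{equation}
for a constant $c\in[0,1]$. We write
\[
   \Phi_v=j_1e_1+j_2e_2,\qquad \nabla^*_ve_1=\varphi\,e_2,\qquad
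   T(e_1,e_2)=\tau_1e_1+\tau_2e_2 .
\]
The definitions of torsion and curvature give, with ${}'=\partial/\partial u$,
\begin{equation}\label{eq:jacobi}
   j_1'=(\tau_1-c)j_2,\qquad j_2'=\varphi+cj_1+\tau_2j_2,\qquad
   \varphi'=-K^*j_2 .
\end{equation}
This linear system has bounded coefficients, and contains no derivative of $K^*$
or $T$. So we can fix $r_0\in(0,1/4]$ such that, for $|u|\le r_0$,
\begin{align}
   (j_1,j_2,\varphi)(0)=(0,1,0)&\ \Longrightarrow\
       |j_1|,\ |j_2-1|,\ |\varphi|\le\tfrac1{10},\label{eq:J1}\\
   (j_1,j_2,\varphi)(0)=(0,0,1)&\ \Longrightarrow\
       |j_1|,\ |j_2-u|,\ |\varphi-1|\le Cu^2\le\tfrac1{10}|u|,\label{eq:J2}
\end{align}
where $C$ is independent of the family. By \eqref{eq:J2}, at vectors of length
at most $r_0$ in its domain, $\exp^*_p$ is a local diffeomorphism that distorts
lengths by a factor of at most $2$. We also take $r_0$ so small that the
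$g^*$-neighborhood of $Z$ of radius $10r_0$ is relatively compact.

\begin{definition}
 A \emph{band} of curvature $c$ is a family $\Phi$ as in \eqref{eq:arc} such that
 $v\mapsto\Phi(0,v)$ is a geodesic with velocity $e_2(0,v)$. Its domain is a
 subset of $[0,r_0]\times[-r_0,r_0]$ that contains $[0,u]\times\{v\}$ whenever
 it contains $(u,v)$.
\end{definition}

By \eqref{eq:J1}, a band is an immersion, and $\Phi^*g^*$ is comparable to
$du^2+dv^2$ with absolute constants. A geodesic in a band with velocity
$\cos\psi\,e_1+\sin\psi\,e_2$ satisfies
\[
   \dot v=\frac{\sin\psi}{j_2},\qquad \dot u=\cos\psi-j_1\dot v,\qquad
   \dot\psi=c\,\dot u-\varphi\,\dot v .
\]
So, as long as $|\psi|\le1/2$, we have $1/2\le\dot u\le2$ and
\begin{equation}\label{eq:graph}
   \frac{dv}{du}=\lambda_1\psi,\qquad \frac{d\psi}{du}=c+\lambda_2\psi,
   \qquad\text{where}\quad \tfrac12\le\lambda_1\le2,\quad|\lambda_2|\le\tfrac15 .
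\end{equation}

A \emph{polygon} is a compact connected subsurface $\Omega\subset M^2$ whose
boundary consists of finitely many geodesic segments, the \emph{sides}, with at
least one vertex on each boundary component. We write the interior $g^*$-angle
at a vertex as $\pi+\alpha$, where $|\alpha|<\pi$; the value $\alpha=0$ is
allowed. Every compact set lies in a polygon. The Gauss--Bonnet formula holds
for any connection compatible with the metric, and reads
\begin{equation}\label{eq:GB}
   \int_\Omega K^*dA^*=2\pi\chi(\Omega)+\sum\alpha .
\end{equation}
Finally, we recall:

\begin{fact}[Huber \cite{H}]\label{fact:huber}
 A complete Riemannian $2$-manifold with $\int|K|\,dA<\infty$ has finite
 topology, that is, it is homeomorphic to a closed surface with finitely many
 points removed.
\end{fact}

\section{Bigons}\label{sec:bigon}
This section concerns a single Riemannian metric. If $\xi$ is a parallel unit
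vector field along an arc $\gamma$, we call
\[
   V(\gamma,\xi)=\int|\inner{\dot\gamma}{J\xi}|\,dt
\]
the \emph{transverse variation} of $\gamma$. It does not control the length of
$\gamma$, which may run back and forth in the direction $\xi$. However, two such
arcs with different directions control the distance between their common
endpoints.

\begin{proposition}\label{prop:bigon}
 In an oriented Riemannian $2$-manifold with $K\le0$, let $W$ be a closed disc
 bounded by two piecewise regular arcs $\gamma_1,\gamma_2$ from $P$ to $Q$,
 without cusps. Let $\xi_i$ be a parallel unit field along $\gamma_i$, and
 $\theta$ the angle between $\xi_1(P)$ and $\xi_2(P)$. Set
 \[
    V=V(\gamma_1,\xi_1)+V(\gamma_2,\xi_2),\qquad A=\int_WdA,\qquad
    \omega=\int_W|K|\,dA .
 \]
 If $10\,\omega<\theta<1/2$, then
 \[
    \operatorname{dist}(P,Q)\le C_0\,\frac{V+\sqrt{\omega A}}{\theta},
 \]
 where $C_0$ is an absolute constant.
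\end{proposition}
\begin{proof}
 Rounding the corners changes all the quantities by arbitrarily little, so we may
 assume that $\partial W$ is smooth.

 \emph{Step 1: Flattening.}
 We use the harmonic majorant, as in \cite{BR}. Identify $W$ conformally with the
 closed unit disc, and write $g=e^{2\phi}|dz|^2$. Let $\phi_0$ be the harmonic
 function with the same boundary values as $\phi$. Then $\phi_0-\phi\ge0$ is the
 Green potential of $|K|\,dA$. So $g_0=e^{2\phi_0}|dz|^2$ is a flat metric with
 $g_0\ge g$, and equality holds along $\partial W$. The geodesic curvatures of
 $\partial W$ in the two metrics differ by the normal derivative of
 $\phi_0-\phi$, whose absolute value has integral $\omega$.

 The $g_0$-area $A_0$ of $W$ is at most an absolute constant times $A$. Indeed,
 let $D_z$ be the disc with center $z$ and radius $(1-|z|)/2$. The mean of the
 Green function over $D_z$ is bounded independently of $z$ and of the pole. The
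 mean value property and Jensen's inequality therefore give
 \[
    e^{2\phi_0(z)}\le\frac{e^{C\omega}}{|D_z|}\int_{D_z}e^{2\phi},
 \]
 and the claim follows by integrating in $z$ and using Fubini's theorem.

 Let $(x,y)\colon(W,g_0)\to\R^2$ be an isometric immersion, and let $\beta$ be
 the direction angle of the image of $\xi_i$ along $\gamma_i$. The total
 variation of $\beta$ on the two arcs is $\omega$. After a rotation we have
 $|\beta|\le1/2$, and by Sard's theorem we may assume that $x|_{\partial W}$ has
 finitely many critical points. With $m=\tan\beta$, we have along the arcs
 \begin{equation}\label{eq:slope}
    |m|\le1,\qquad |dm|\le2|d\beta|,\qquad |dy-m\,dx|\le2\,dV .
 \end{equation}
 Moreover, if $m_i$ is any value of $m$ on $\gamma_i$, then $m_1-m_2$ has a fixed
 sign and $|m_1-m_2|\ge\theta/2$.

 \emph{Step 2: The tree of fibers.}
 We call the components of the level sets of $x$ \emph{fibers}. Each is a point or
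 a vertical segment. The space of fibers is a finite graph, whose vertices are the
 fibers containing $P$, $Q$ or a critical point of $x|_{\partial W}$. Any other
 fiber is a chord, which separates $W$. So the graph is a tree. We parametrize its
 edges by $s$, with $ds=|dx|$, and denote by $w$ the length of a chord. At a
 vertex, the limits of $w$ along the edges on its left add up to the length of the
 fiber, and so do the limits along the edges on its right. We refer to this as
 the \emph{balance} at the vertex.

 The \emph{spine} is the path in the tree from the fiber of $P$ to the fiber of
 $Q$. A chord off the spine cuts off a part of $W$ containing neither $P$ nor
 $Q$, bounded by the chord and a subarc of one $\gamma_i$. Let $A'$ be the
 $g_0$-area of this part, and let $V'$ and $\omega'$ be the transverse variation
 and the variation of $\beta$ on the subarc. We claim that
 \begin{equation}\label{eq:branch}
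    w\le2V'+2\sqrt{\omega'A'} .
 \end{equation}
 We start from the terminal vertices, where $w=0$, and move toward the spine.
 Along an edge, $\omega'$ is non-decreasing, $dA'=w\,ds$, and
 $dw\le2\,dV'+2\omega'\,ds$ by \eqref{eq:slope}. Wherever \eqref{eq:branch}
 fails, we have
 \[
    d\bigl(2\sqrt{\omega'A'}\bigr)\ge\sqrt{\omega'/A'}\;w\,ds\ge2\omega'\,ds ,
 \]
 so the excess of the left side over the right side cannot increase. Hence
 \eqref{eq:branch} persists along edges. It persists across vertices by the
 balance and the Cauchy--Schwarz inequality. This proves the claim. Consequently,
 the limit widths of all the edges that branch off from the spine have sum at
 most
 \[
    E=2V+2\sqrt{\omega A_0}.
 \]

 \emph{Step 3: The spine.}
 Let $\Lambda$ be the length of the spine, which we orient from $P$ to $Q$. Its
 chords separate $P$ from $Q$, so each joins a point of $\gamma_1$, at height
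 $y_1$, to a point of $\gamma_2$, at height $y_2$. As one crosses these chords
 toward $Q$, the arc $\gamma_1$ is always on the same side, say on the left. Thus
 $w=(y_1-y_2)\,dx/ds$ on every edge of the spine, whether $dx/ds$ is $1$ or $-1$.
 By \eqref{eq:slope},
 \[
    |dw-(m_1-m_2)\,ds|\le2\,dV .
 \]
 Set $w=0$ before the first vertex and after the last. By the balance, the jump
 of $w$ at a vertex is at most the sum of the widths branching off there. Since
 $m_1-m_2$ has a fixed sign, we obtain $\theta\Lambda/2\le2V+E\le2E$.

 Now join $P$ to $Q$ by following $\gamma_1$ over the edges of the spine, and
 moving vertically inside the fibers at its vertices. The first parts have total
 length at most $2\Lambda+2V$. Almost every point of the vertical parts is
 adjacent to an edge off the spine. Indeed, a point of a fiber can have spine
 edges on both sides only if the spine passes from one side of the fiber to the
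 other. In that case $\gamma_1$ is at the top of both limit chords, or at the
 bottom of both, and our segment avoids the interior of their overlap. So the
 vertical parts have total length at most $E$. The path thus has $g_0$-length at
 most $8E/\theta+2E$, and $g\le g_0$.
\end{proof}

\section{Rails and concave boundaries}\label{sec:rail}
We return to the situation of Section~\ref{sec:prelim}.

\begin{definition}
 A \emph{rail} is a smooth curve $\gamma(t)$ in $M^2\setminus Z$, together with a
 $\nabla$-parallel $g$-unit field $\xi$ along it, such that
 \begin{equation}\label{eq:rail}
    \inner{B\dot\gamma}{\xi}=1,\qquad
    |\inner{\dot\gamma}{J\xi}|<2/\sqrt\eps .
 \end{equation}
\end{definition}

The field $\xi^*=B^{-1}\xi$ is $g^*$-unit and $\nabla^*$-parallel, and
$g^*(\dot\gamma,\xi^*)=1$. Thus a rail advances steadily in the dual geometry,
while its transverse variation for $g$ grows at a bounded rate. Up to
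reparametrization, being a rail is an open condition in the $C^1$-topology.

\begin{lemma}\label{lem:rail}
 Every $g$-unit vector on $M^2\setminus Z$ is the initial value of $\xi$ for a
 rail that continues as long as it stays in a compact subset of
 $M^2\setminus Z$.
\end{lemma}
\begin{proof}
 For a unit vector $\xi$, the vectors $\dot\gamma$ satisfying \eqref{eq:rail} form
 a convex set. If $\inner{B\xi}{\xi}\ne0$, it contains a multiple of $\xi$. If
 $\inner{B\xi}{\xi}=0$, then $\inner{BJ\xi}{\xi}^2=-\det B\ge\eps$, and it
 contains a multiple of $J\xi$. Each such choice extends smoothly to nearby $\xi$.
 A partition of unity on the unit tangent bundle gives a smooth choice $X(\xi)$,
 and the integral curves of its horizontal lift are rails.
\end{proof}

A band of positive curvature is concave toward decreasing $v$. The next
proposition says that it cannot run off the surface on that side.

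\begin{proposition}\label{prop:concave}
 Let $\Phi$ be a band of curvature $c>0$ defined on $[0,\ell]\times(v_-,v_+]$.
 Suppose that, for some $\eta>0$, the strips $\{u\le\eta\}$ and
 $\{u\ge\ell-\eta\}$ have relatively compact images. Then the image of $\Phi$ is
 relatively compact.
\end{proposition}
\begin{proof}
 Suppose not. The image has $g^*$-diameter less than $10r_0$, so it does not meet
 $Z$. We pull back $g$ and $B$ by $\Phi$. For $v_0\in(v_-,v_+)$, set
 \[
    D=[0,\ell]\times[v_0,v_+],\qquad h=v-v_0 .
 \]
 Let $d$ be the intrinsic distance of $(D,g)$, and let $r=d(O,\cdot)$, where
 $O=(0,v_+)$. We let $v_0$ tend to $v_-$, and denote by $C$ constants independent
 of $v_0$.

 \emph{Step 1: An extremal point.}
 Let $P$ be a maximum point of $r+h^{1/8}$ on $D$, and set
 \[
    \delta=h(P),\qquad R=\delta^{1/8},\qquad \theta=\delta^{2/3}.
 \]
 Since $r$ is Lipschitz on $D$, we have $\delta>0$. The completeness of $g$ gives
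 $\max r\to\infty$, and so $r(P)\to\infty$. But $r$ stays bounded on the two
 strips, where $g\le Cg^*$, and on $\{v\ge v'\}$ for each fixed $v'>v_-$. Hence
 $\delta\to0$, and the coordinate $u_P$ of $P$ lies in $(\eta,\ell-\eta)$ for
 $v_0$ near $v_-$. By the choice of $P$, every $X\in D$ satisfies
 \begin{align}
    d(P,X)\le6R&\ \Longrightarrow\ h(X)\le7^8\delta,\label{eq:low}\\
    h(X)\ge\delta-C\theta^2&\ \Longrightarrow\ r(X)\le r(P)+o(R).\label{eq:back}
 \end{align}
 By \eqref{eq:dual}, the $g$-area and the total absolute curvature of the
 rectangle $\{h\le7^8\delta\}$ are at most $C\delta$.

 \emph{Step 2: Two rails.}
 Fix $\eta_1>0$, small in comparison with $\eta$, $r_0$ and $v_+-v_-$, and let
 $I=[u_P-\eta_1,u_P+\eta_1]$. By \eqref{eq:graph}, a geodesic that starts over $I$
 with $h\le C\delta$ and $|\psi|\le3\eta_1$ keeps $|\psi|<1/2$ and stays below the
 top of $D$, as long as it is over $I$. So it is a graph over all of $I$ unless it
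 reaches the bottom $h=0$.

 Consider the two geodesics through $P$ with $\psi=\pm\theta/2$. Over $I$, they
 satisfy $|\psi|\le2c\eta_1$ and $d\psi/du\ge c/2$. Thus $\psi$ vanishes within
 $\theta/c$ of $u_P$, and
 \begin{equation}\label{eq:parabola}
    h\ge\delta-C\theta^2+\frac{c}{16}(u-u_P)^2>0
 \end{equation}
 along them. Let $\xi_1^*,\xi_2^*$ be their upward $g^*$-unit normals at $P$. Let
 $(\gamma_i,\xi_i)$ be rails as in Lemma~\ref{lem:rail}, starting at $P$ with
 $\xi_i=B\xi_i^*$. The $g$-angle between $\xi_1$ and $\xi_2$ at $P$ is $\theta$.

 Let $L_i(t)$ be the geodesic through $\gamma_i(t)$ that is $g^*$-orthogonal to
 $B^{-1}\xi_i(t)$. We write it as a graph $h=G_i(t,u)$ over $I$, as long as this
 is possible. This family of geodesics has $(j_2,\varphi)=(1,0)$ at $\gamma_i(t)$.
 For geodesics, the equations \eqref{eq:jacobi} for $(j_2,\varphi)$ do not involve
 $j_1$. So the bounds \eqref{eq:J1} on $j_2$ and $\varphi$ hold, however fast
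 $\gamma_i$ moves along $L_i(t)$. At fixed $u$, we obtain
 \begin{equation}\label{eq:sweep}
    \tfrac12\le\partial_tG_i\le2,\qquad |\partial_t\psi|\le C .
 \end{equation}
 While $d(P,\gamma_i(t))\le6R$, it follows from \eqref{eq:low},
 \eqref{eq:parabola} and \eqref{eq:sweep} that $t\le C\delta$, that $\gamma_i(t)$
 satisfies $|u-u_P|\le C\sqrt\delta$, and that $L_i(t)$ stays within $C\delta$ of
 $L_i(0)$ and above it. So both the rail and the graphs continue, and the rail
 must reach distance $6R$ from $P$ by time $C\delta$.

 We stop $\gamma_i$ shortly before this first happens, at a point $Q_i$ with
 $d(P,Q_i)>5R$. After a small perturbation, we may assume that the two rails meet
 transversally, hence at finitely many points. Each is a simple arc by
 \eqref{eq:sweep}. By \eqref{eq:rail} and \eqref{eq:back},
 \begin{equation}\label{eq:tworails}
    V(\gamma_i,\xi_i)\le C\delta,\qquad r(Q_i)\le r(P)+o(R).
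 \end{equation}

 \emph{Step 3: A short cross-cut.}
 Take a smooth function $\rho$ on $D$ with $|\rho-d(P,\cdot)|\le\delta$ and
 $|d\rho|_g\le2$. By \eqref{eq:low} and the coarea formula, there is a generic
 value $s\in[R,2R]$ such that the level set $\{\rho=s\}$ has $g$-length at most
 $C\delta/R$. We may assume that this set is a smooth curve, transverse to
 $\partial D$ and to the rails, which avoids the corners of $D$ and the common
 points of the rails. Each of its components separates the disc $D$. A generic
 path from $P$ to $O$ crosses the level set an odd number of times, so some
 component $\Sigma$ separates $P$ from $O$.

 Both rails meet $\Sigma$. Otherwise $\Sigma$ would separate some $Q_i$ from $O$,
 and a shortest path from $O$ to $Q_i$ would contain a point $X\in\Sigma$. Then
 \[
    r(Q_i)=r(X)+d(X,Q_i)\ge r(P)+d(P,Q_i)-2\,d(P,X)\ge r(P)+R-2\delta,
 \]
 contradicting \eqref{eq:tworails}.

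 We cut each rail at its first point on $\Sigma$, and let $Q$ be the new endpoint
 of $\gamma_1$. We prolong $\gamma_2$ along $\Sigma$ to $Q$, and extend $\xi_2$ by
 parallel transport. Now $\gamma_1$ and $\gamma_2$ are simple arcs from $P$ to $Q$
 in the interior of $D$, they lie in $\{h\le7^8\delta\}$, and
 \begin{equation}\label{eq:arcs}
    d(P,Q)\ge R-\delta,\qquad
    V(\gamma_1,\xi_1)+V(\gamma_2,\xi_2)\le C\delta/R .
 \end{equation}

 \emph{Step 4: A chain of bigons.}
 Set $P_0=P$, and let $P_{k+1}$ be the first point of $\gamma_1$ after $P_k$ that
 lies on $\gamma_2$ after $P_k$. This process ends with $P_n=Q$. The two subarcs
 from $P_k$ to $P_{k+1}$ meet only at their endpoints, and so bound a disc $W_k$.
 Let $A_k$ and $\omega_k$ be its $g$-area and total absolute curvature. The discs
 may overlap, but we claim that
 \begin{equation}\label{eq:sum}
    \sum_k(A_k+\omega_k)\le C\delta .
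 \end{equation}
 The last disc lies in $\{h\le7^8\delta\}$, and so contributes at most $C\delta$.
 Any other $W_k$ is bounded by arcs of the rails. Write $P_k=\gamma_i(t_i^k)$, let
 $u_k$ be the $u$-coordinate of $P_k$, and set
 $\Delta_k=\sum_i(t_i^{k+1}-t_i^k)$. With $F_i(t,u)=\int_{u_k}^uG_i(t,u')\,du'$,
 we have $h\,du=dF_i-\partial_tF_i\,dt$ along $\gamma_i$. By \eqref{eq:sweep},
 \[
    \int_{W_k}du\,dh=\left|\int_{\partial W_k}h\,du\right|
    \le\left|\int_{u_k}^{u_{k+1}}\bigl(G_1(t_1^k,u)-G_2(t_2^k,u)\bigr)\,du\right|
       +C\Delta_k .
 \]
 The last integrand is $O(\Delta_k)$ at $u=u_{k+1}$, again by \eqref{eq:sweep}.
 Both geodesics $L_i(t_i^k)$ pass through $P_k$. On the side of $u_k$ that
 contains $u_{k+1}$, rotate the one that starts lower about $P_k$ until it becomes
 the other. By \eqref{eq:J2} it moves upward, hence stays in $D$, and its speed is
 comparable to $|u-u_k|$. So the absolute value of the integrand is comparable to
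 $|u-u_k|$ times the angle of rotation. It is therefore $O(\Delta_k)$ on the whole
 interval. By \eqref{eq:dual} we get $A_k+\omega_k\le C\Delta_k$, and
 \eqref{eq:sum} follows because $\sum\Delta_k\le C\delta$.

 The angle between $\xi_1$ and $\xi_2$ changes by $\pm\omega_k$ from $P_k$ to
 $P_{k+1}$. By \eqref{eq:sum}, it equals $\theta+O(\delta)$ at every $P_k$. So
 Proposition~\ref{prop:bigon} applies to each $W_k$. Summing over $k$ and using
 \eqref{eq:arcs} and \eqref{eq:sum}, we obtain
 \[
    \delta^{1/8}-\delta\le d(P,Q)\le C\,\frac{\delta}{R\,\theta}=C\,\delta^{5/24}.
 \]
 This is false for small $\delta$.
\end{proof}

\section{Convexity}\label{sec:convex}
In this section and the next, lengths and angles are those of $g^*$. We first
show that a short geodesic cannot approach the metric boundary unless one of its
endpoints does.

\begin{proposition}\label{prop:convex}
 There is an absolute constant $C_1$ with the following property. If
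 $0<\eta\le r_0$, and $\gamma\colon[0,\ell]\to M^2$ is a unit speed geodesic with
 $\ell\le r_0/3$ and $\iota>2\eta$ at both endpoints, then $\iota\ge\eta^2/C_1$
 along $\gamma$.
\end{proposition}
\begin{proof}
 Take a band $\Phi$ of curvature $c=\eta/4$ with $\Phi(0,0)=\gamma(0)$, in which
 $\dot\gamma(0)$ has angle $\psi=-\eta$. There are two such bands, one for each
 orientation of the frame $e_1,e_2$. The geodesic $\Phi(0,v)$ exists for
 $|v|\le\eta$. We define $\Phi$ on the largest possible subset $\mathcal D$ of
 $[0,r_0]\times[-\eta,\eta]$, which is relatively open. As long as $\gamma$ lifts
 to $\mathcal D$, \eqref{eq:graph} shows that $|\psi+\eta|\le\eta/4$, and that the
 lift is a graph $v=\Gamma(u)$ with
 \begin{equation}\label{eq:lift}
    u\le\tfrac23r_0,\qquad -3\eta\le\Gamma'\le-\eta/4,\qquad |v|\le\tfrac34\eta .
 \end{equation}

 Suppose that $\gamma$ lifts on $[0,s_1)$, where $0<s_1\le\ell$. The lift
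 converges to a point $(u_1,v_1)$, and $\mathcal D$ contains the triangle
 \[
    \{(u,v)\,;\,0\le u<u_1,\ v_1<v\le\Gamma(u)\}.
 \]
 For small $\eta_1>0$, the part $u\le\eta_1$ of the triangle is mapped within
 distance $\eta_1$ of the geodesic $\Phi(0,\cdot)$, and the part
 $u\ge u_1-2\eta_1$ is mapped within distance $2\eta_1$ of $\gamma$. So these parts
 have relatively compact images. Applying Proposition~\ref{prop:concave} to
 $[0,u_1-\eta_1]\times(v_1,\Gamma(u_1-\eta_1)]$, we see that the whole triangle has
 relatively compact image. By continuous dependence on initial data, the curve
 $\Phi(\cdot,v_1)$ then exists on $[0,u_1]$. Hence $(u_1,v_1)\in\mathcal D$. It
 follows that all of $\gamma$ lifts.

 We thus obtain a compact immersed triangle on each side of $\gamma$. Gluing the
 two along $\gamma$ gives a compact disc $\Delta$, whose interior is immersed in
 $M^2$. Let $s(u)$ be the parameter of the point of $\gamma$ with coordinate $u$.
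 The functions $s(u)$ and $\Gamma(u)-v$ on the two triangles agree along $\gamma$,
 and are Lipschitz on $\Delta$ with an absolute constant. By \eqref{eq:lift}, each
 point of $\partial\Delta$ satisfies
 \[
    s=0,\qquad\text{or}\qquad s\ge\ell-\eta/2,\qquad\text{or}\qquad
    \Gamma(u)-v\ge\eta^2/16 .
 \]
 So, if $\eta\le s\le\ell-\eta$, the point $\gamma(s)$ is at distance at least
 $\eta^2/C_1$ from $\partial\Delta$. Any shorter path from $\gamma(s)$ lifts to
 $\Delta$, and cannot be divergent. For the remaining values of $s$, we have
 $\iota(\gamma(s))>\eta$.
\end{proof}

\begin{corollary}\label{cor:fan}
 Let $q\colon[0,\ell]\to M^2$ be a unit speed path with $q(0)=\exp^*_pw_0$, where
 $|w_0|+2\ell\le r_0/3$. Then $q(t)=\exp^*_pw(t)$ for a path
 $w\colon[0,\ell]\to T_pM^2$ with $w(0)=w_0$ and $|\dot w|\le2$.
\end{corollary}
\begin{proof}
 A lift exists locally and satisfies $|\dot w|\le2$. If it exists on $[0,t_1)$, it
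 has a limit $w_1$. By Proposition~\ref{prop:convex}, $\iota$ has a positive lower
 bound on the geodesic segments determined by $w(t)$ for $t<t_1$. The same bound
 holds on the limit geodesic as long as it is defined, so that geodesic does not
 diverge. Hence $w_1$ lies in the domain of $\exp^*_p$, and the lift continues.
\end{proof}

\section{Total curvature}\label{sec:total}
When $\nabla^*$ has torsion, its geodesics need not minimize length, so we
cannot appeal to the theorems of Hopf--Rinow and Myers. We use instead a linear
isoperimetric inequality that improves itself. For a polygon $\Omega$, let
$L(\Omega)$ be its perimeter, and set
\[
   m(\Omega)=\int_\Omega K^*dA^*-4\pi .
\]
We call $\Omega$ \emph{large} if its interior contains $Z$ and $m(\Omega)>0$. By
\eqref{eq:dual}, $m$ does not decrease when a large polygon is enlarged.

\begin{proposition}\label{prop:iso}
 Let $\mu\ge0$ and $c>0$ satisfy
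 \[
    \mu c<1,\qquad \sup_{M^2\setminus Z}(\tau-\mu K^*)<c .
 \]
 If $\mu m\le L$ for all large polygons, then $m\le cL$ for all large polygons.
\end{proposition}
\begin{proof}
 Choose $0<c_0<c_1<c_2<c$ with $\tau-\mu K^*\le c_0$ outside $Z$. We take a small
 $r_1\in(0,r_0/20)$, and then a much smaller $\eta>0$. For a polygon with $n$
 sides, of lengths $\ell_1,\dots,\ell_n$, we set
 \[
    \F=L-\mu m+\eta\Bigl(n+\tfrac32\chi+r_1^{-2}\sum_j\ell_j^2\Bigr).
 \]
 For large polygons, \eqref{eq:GB} gives $n+2\chi>0$, and so
 $n+\frac32\chi\ge n/4$.

 Fix a large polygon $\Omega_0$, and take a minimizing sequence for $\F$ among
 the polygons containing $\Omega_0$. Since $L-\mu m\ge0$, the numbers $n$ and
 $\ell_j$ stay bounded. Passing to a subsequence, we may assume that the
 boundaries have the same combinatorial type, and that all side lengths and angles
 converge. We mark limits by a bar. Inserting a vertex at the midpoint of a side
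 changes $\F$ by $\eta(1-\ell_j^2/(2r_1^2))$, so $\bar\ell_j<2r_1$ for all $j$.

 Consider a vertex, with angle $\pi+\alpha$, on a boundary component that has at
 least three vertices. Let $\ell_1\le\ell_2$ be the lengths of the adjacent sides.
 We shall show that
 \begin{equation}\label{eq:angle}
    \bar\alpha\le c_2\bar\ell_1 .
 \end{equation}
 For this we may assume that $\bar\alpha>0$.

 \emph{Step 1: Filling the corner.}
 Let $p$ be the far endpoint of the first side, and let $q(t)$, $0\le t\le\ell_2$,
 run along the second side from the vertex. By Corollary~\ref{cor:fan}, the first
 side extends to a family of geodesics $E_t$ from $p$ to $q(t)$. Their lengths
 $\ell(t)$ satisfy $|\dot\ell|\le2$ and $\ell\le6r_1$. Let $\alpha(t)$ be the angle
 between $E_t$ and $\dot q(t)$. The lift of $q$ to $T_pM^2$ is not radial at $t=0$.
 By the uniqueness of geodesics, it is never radial and never meets the origin. So
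 $\ell(t)>0$ and $0<\alpha(t)<\pi$.

 The variation field of $E_t$ is the multiple of the solution \eqref{eq:J2} for
 which $j_2(\ell)=\sin\alpha$. In particular, $E_t$ moves toward the exterior. By
 \eqref{eq:jacobi},
 \[
    \dot\ell=\cos\alpha-\int_0^\ell\tau_1j_2\,du,\qquad
    |\dot\alpha|=|\varphi(\ell)|\le\frac2\ell,\qquad
    \int_0^\ell j_2\,du=\bigl(1+O(r_1)\bigr)\frac{\ell\sin\alpha}{2}.
 \]
 Replace the part of the boundary from $p$ to $q(t)$ by $E_t$. As long as the new
 boundary is embedded, it bounds an increasing family of polygons, for which
 $\dot m=\int_0^\ell K^*j_2\,du$. If $r_1$ is small enough, then
 \[
    \frac{d}{dt}(L-\mu m)=\cos\alpha-1-\int_0^\ell(\tau_1+\mu K^*)j_2\,du
    \le\cos\alpha-1+\frac{c_1}2\,\ell\sin\alpha .
 \]
 Since $\dot\ell\le1+C\ell\sin\alpha$, for $\eta$ small enough we get
 \begin{equation}\label{eq:descent}
    \frac{d\F}{dt}\le\cos\alpha-1+\frac{c_2}2\,\ell\sin\alpha
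       +\frac{2\eta}{r_1^2}\,(\ell+t-\ell_2).
 \end{equation}

 \emph{Step 2: Contact.}
 Suppose that the boundary first ceases to be embedded at $t=t_0$. Then
 $E=E_{t_0}$ touches the boundary from outside. No two sides cross at this first
 moment, and two geodesics with a common tangent overlap. Moreover, $E$ does not
 overlap itself, because the region swept out before $t_0$ is covered only once.
 So each component of the contact set along $E$ is a vertex or a chain of whole
 sides.

 Delete the doubled segments, and move the newly created corners slightly into the
 exterior. This gives a polygon containing $\Omega_0$, and it does not increase
 $L-\mu m$ or $\sum\ell_j^2$, up to an arbitrarily small error. A component of the
 contact set has one of the following effects:
 \begin{itemize}
  \item if it is interior to $E$, then $\chi$ decreases by $1$ and $n$ increases
        by at most $1$;
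  \item if it is a chain containing just one end of $E$, then $\chi$ is unchanged
        and $n$ decreases by at least $1$;
  \item if it is all of $E$, then $\chi$ increases by $1$ and $n$ decreases by at
        least $2$.
 \end{itemize}
 In each case $n+\frac32\chi$ decreases by at least $1/2$. So a contact lowers
 $\F$ by at least $\eta/3$.

 \emph{Step 3: Proof of \eqref{eq:angle}.}
 If $\bar\ell_2=0$, we let $t$ run to $\ell_2$. By \eqref{eq:descent}, $\F$
 increases by at most $o(1)$ along the sequence. Then it drops by at least
 $\eta/3$, because either a contact occurs or a vertex disappears. This is
 impossible for a minimizing sequence.

 Next suppose that $\bar\ell_2>0$ and that \eqref{eq:angle} fails. Then the right
 side of \eqref{eq:descent} is bounded above by a fixed negative number on a fixed
 interval $[0,t_1]$, for all late terms of the sequence. When $\bar\ell_1=0$, this
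 follows from $\ell\le\ell_1+2t$ and the presence of the term $-\ell_2$. When
 $\bar\ell_1>0$, it follows from the bounds on $\dot\ell$ and $\dot\alpha$, and from
 \[
    1-\cos\bar\alpha>\frac{c_2}{2}\,\bar\ell_1\sin\bar\alpha ,
 \]
 which holds because $c_2\bar\ell_1<\bar\alpha\le\pi$. With or without a contact,
 $\F$ again drops by a fixed amount. This contradiction proves \eqref{eq:angle}.

 \emph{Step 4: Conclusion.}
 Let $k$ be the number of boundary components, so that $\chi\le2-k$. A component
 with at most two vertices contributes at most $2\pi$ to $\sum\alpha$. So
 \eqref{eq:GB} and \eqref{eq:angle} give
 \[
    m=2\pi\chi-4\pi+\sum\alpha\le c_2L+o(1).
 \]
 Since $m\ge m(\Omega_0)>0$, the late terms of the sequence satisfy $m\le cL$, and
 hence $\F\ge L-\mu m\ge(c^{-1}-\mu)\,m(\Omega_0)$. Therefore
 \[
    (c^{-1}-\mu)\,m(\Omega_0)\le\inf\F\le\F(\Omega_0).
 \]
 Letting $\eta\to0$, we obtain $m(\Omega_0)\le cL(\Omega_0)$.
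\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
 Suppose that $\int|K|\,dA=\infty$. By \eqref{eq:dual}, large polygons exist. Let
 $\lambda>0$ be the supremum of $m/L$ over all of them. Since $\tau$ is bounded,
 Proposition~\ref{prop:iso} with $\mu=0$ shows that $\lambda<\infty$. Outside $Z$,
 \eqref{eq:dual} gives
 \[
    \tau-\frac{K^*}{\lambda}\le\tau-\frac{\tau^2}{(4-\eps)\lambda}
    \le\Bigl(1-\frac\eps4\Bigr)\lambda .
 \]
 So Proposition~\ref{prop:iso} applies with $\mu=1/\lambda$ and
 $c=(1-\eps/8)\lambda$. It yields $\lambda\le c$, a contradiction. The finiteness
 of the topology follows from Fact~\ref{fact:huber}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
 Write $\kappa=\kappa(a,b)$. We first check that $\kappa\le\min\{a,0\}$ and
 \begin{equation}\label{eq:algebra}
    (b-\sigma)(\sigma-a)\le4|\kappa|(\sigma-\kappa)\qquad(a\le\sigma\le b).
 \end{equation}
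 If $3a+b\le0$, this follows from $0\le b-\sigma\le b-a\le-4a$. If $3a+b>0$, then
 $a+b>0$ and $a-\kappa=(3a+b)^2/(8(a+b))$, and we have the identity
 \begin{equation}\label{eq:square}
    4|\kappa|(\sigma-\kappa)-(b-\sigma)(\sigma-a)
    =\Bigl(\sigma-\frac{a+b}2-2\kappa\Bigr)^2 .
 \end{equation}

 (2): Outside a compact set, $f$ is an immersion whose induced metric is the
 restriction of a complete metric $g$. Let $B$ be its shape operator, $\sigma$ the
 sectional curvature of $N^3$ on its tangent planes, and $X,Y$ an orthonormal
 tangent basis. In dimension three every bivector is decomposable, so the
 curvature operator $\mathcal R$ of $N^3$ has its eigenvalues in $[a,b]$. The
 equations of Gauss and Codazzi give
 \[
    \det B=K-\sigma,\qquad |\mathcal R(X\wedge Y)|^2=\sigma^2+|d^\nabla B|^2 .
 \]
 Evaluating $(b-\mathcal R)(\mathcal R-a)\ge0$ on $X\wedge Y$, we get
 $|d^\nabla B|^2\le(b-\sigma)(\sigma-a)$. Where $K\le\kappa-\eps$, it follows from
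 \eqref{eq:algebra} that
 \[
    \det B\le K-\kappa\le-\eps,\qquad
    |d^\nabla B|^2\le\frac{4|\kappa|}{|\kappa|+\eps}\,K\det B .
 \]
 So \eqref{eq:hyp} holds with a smaller $\eps$, and Theorem~\ref{thm:C} applies.
 The ends have finite area because $|K|\ge\eps$ on them.

 (1): If $\sup K<\kappa$, we apply (2) to the universal cover of the surface, and
 find that it has finite area. But a complete simply connected surface with $K<0$
 has infinite area.
\end{proof}

Theorem~\ref{thm:C} does not require $K$ to stay away from $0$, nor the ambient
space to be Riemannian.

\begin{corollary}\label{cor:other}
 The following have finite topology, and ends of finite total curvature{\rm:}
 \begin{enumerate}
  \item a complete front in the unit sphere $S^3$ with $K\le0$ outside a compact
        set{\rm;}
  \item a complete spacelike surface in anti-de Sitter $3$-space of curvature
        $-1$, with $-1+\eps\le K\le0$ outside a compact set for some $\eps>0$.
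 \end{enumerate}
\end{corollary}
\begin{proof}
 In both cases $d^\nabla B=0$. The Gauss equation gives $\det B=K-1$ in the first
 case, and $\det B=-1-K$ in the second. So \eqref{eq:hyp} holds.
\end{proof}

\section{Examples}\label{sec:example}
The pseudosphere in $\R^3$ is a complete front with $K=-1$, one cuspidal edge and
two ends of finite area. So Theorem~\ref{thm:A}\,(2) is not vacuous. We now
examine the constants and the completeness hypothesis.

\begin{example}[The constant $4$]\label{ex:four}
 Let $k,\beta>0$. The metric $g=dx^2+e^{2kx}dy^2$ on $\R^2$ is complete, with
 $K=-k^2$. The orthonormal frame $X=\partial_x$, $Y=e^{-kx}\partial_y$ is parallel
 in the direction $X$, and $\nabla_YX=kY$. Define $BX=\beta X$ and $BY=-\beta Y$.
 Then $\nabla_XB=0$ and $(\nabla_YB)X=2k\beta Y$, so
 \[
    \det B=-\beta^2,\qquad |d^\nabla B|^2=4k^2\beta^2=4K\det B .
 \]
 The total curvature is infinite. Hence Theorem~\ref{thm:C} fails if $4-\eps$ is
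 replaced by $4$.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
 If $3a+b\le0$, take a totally geodesic plane in the space form of curvature $a$.
 If $a=b>0$, take a Clifford torus in the round sphere. In the remaining case,
 $a<b$ and $3a+b>0$. With $\kappa=\kappa(a,b)$, we define $k,\beta>0$ and $\sigma$
 by
 \[
    k^2=-\kappa,\qquad
    \sigma=\frac{a+b}2+2\kappa,\qquad
    \beta^2=\sigma-\kappa=\frac{(3a+b)(a+3b)}{8(a+b)} .
 \]
 By \eqref{eq:square}, we have $4k^2\beta^2=(b-\sigma)(\sigma-a)$; in particular
 $a<\sigma<b$. On $\R^2\times(-t_0,t_0)$, consider the metric
 \[
    \Bigl(1-\beta t-\frac{\sigma}{2}t^2\Bigr)^2dx^2
    +\Bigl(1+\beta t-\frac{a+b-\sigma}{2}t^2\Bigr)^2e^{2kx}dy^2+dt^2 .
 \]
 The surface $t=0$ has the metric and the shape operator of
 Example~\ref{ex:four}, so it is complete with $K=\kappa$. Along it, the curvature
 operator in the basis $X\wedge Y$, $Y\wedge\partial_t$, $X\wedge\partial_t$ is
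 \[
    \begin{pmatrix}
       \sigma & \pm2k\beta & 0\\
       \pm2k\beta & a+b-\sigma & 0\\
       0&0&\sigma
    \end{pmatrix},
 \]
 with eigenvalues $a$, $b$ and $\sigma$. The isometry group is transitive on each
 level of $t$, so the eigenvalues depend only on $t$. Now perform this construction
 for $a',b'$ close to $a,b$, with $a<a'<b'<b$. Then
 $\kappa(a',b')<\kappa(a,b)+\eps$, and for small $t_0$ the sectional curvature lies
 in $[a,b]$.
\end{proof}

A weakly complete flat front of finite type in $H^3$ has complete parallel fronts
\cite[Theorem~A]{KRUY}. For negative curvature, the two notions of completeness
lead to opposite answers in Efimov's problem.

\begin{example}[A weakly complete surface]\label{ex:weak}
 For $1<r<2$, set $s=(r-1)(2-r)$ and $u(r)=\frac1{10}\,s\sin(1/s)$. Consider the
 helicoidal surface
 \[
    f(r,\vartheta)=\Bigl(r\cos\vartheta,\ r\sin\vartheta,\
        \vartheta+\int_{3/2}^ru\,dr\Bigr)\in\R^3
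    \qquad(1<r<2,\ \vartheta\in\R).
 \]
 Since $|u|\le1/40$ and $|uu'|\le1/80$, we have
 \[
    K=\frac{r^{-1}uu'-r^{-4}}{(1+u^2+r^{-2})^2}<-\frac1{100}.
 \]
 The third component of the unit normal $\nu$ is bounded away from zero, and
 $u=-(\nu_1\cos\vartheta+\nu_2\sin\vartheta)/\nu_3$. So $r$, $\vartheta$ and $u$
 are Lipschitz for the sum of the first and third fundamental forms. As $u$ has
 infinite variation near $r=1$ and near $r=2$, every divergent path has infinite
 length in this metric. Thus $f$ is a weakly complete immersion with $\sup K<0$ and
 infinite area, and both parts of Theorem~\ref{thm:A} fail under weak
 completeness.
\end{example}

In the last case of the proof of Theorem~\ref{thm:B}, the ambient manifold is not
complete. So we leave the following open:

\begin{problem}
 When $a<b$ and $3a+b>0$, is $\kappa(a,b)$ still optimal among complete
 $3$-manifolds?
\end{problem}

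\end{document}
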